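\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{Z}_{\geq 0}}
\newcommand{\bfI}{\mathbf{I}}
\newcommand{\sfQ}{\mathsf{Q}}
\newcommand{\sfP}{\mathsf{P}}
\newcommand{\sfr}{\mathsf{r}}
\newcommand{\sfv}{\mathsf{v}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\boldR}{\boldsymbol{\mathcal{R}}}
\newcommand{\Yhg}{Y_\hbar(\g)}
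\newcommand{\Top}{\operatorname{T}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\pow}[1]{[\![#1]\!]}
\newcommand{\lau}[1]{(\!(#1)\!)}
\allowdisplaybreaks

\title[A product formula for the Yangian $R$--matrix]
{A product formula for the universal $R$--matrix of the Yangian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 17B37. Secondary: 81R10}

\begin{document}

\begin{abstract}
For every semisimple Lie algebra, we write the triangular factors of the
universal $R$--matrix of the Yangian as explicit ordered products of
exponentials of simple tensors. The factorization conjectured by Khoroshkin
and Tolstoy in 1996, which is known to fail for some normal orders, thus
holds in every type for a suitable one.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\Yhg$ be the Yangian of a complex semisimple Lie algebra $\g$.
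Drinfeld's universal $R$--matrix $\RR(s)$ \cite{D1} has a Gaussian
decomposition
\[
\RR(s)=\RR^+(s)\RR^0(s)\RR^-(s),\qquad \RR^+(s)=\RR^-_{21}(-s)^{-1}.
\]
The diagonal factor is known explicitly, through the work of
Khoroshkin--Tolstoy \cite{KT}, Gautam--Toledano Laredo \cite{GTL2} and
Gautam--Toledano Laredo--Wendlandt \cite{GTLW}. A formula for $\RR(s)$
therefore amounts to one for $\RR^-(s)$, which is constructed in
\cite[Thm.~4.1]{GTLW} by a recursion on the root lattice.

For $\g=\mathfrak{sl}_2$, the lower triangular factor is an infinite product
of exponentials \cite[\S5]{KT}. Khoroshkin and Tolstoy conjectured that in
general it is a product with one exponential for each real affine root
$-\beta+n\delta$, where $\beta$ is a positive root and $n\geq0$, taken in any
normal order. Appel, Gautam and Wendlandt \cite{AGW} disproved this, using
orders in which the roots with the same $\beta$ are consecutive. Their
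theorem left open whether the $R$--matrix has a product formula at all.

The closest later results concern the Theta series of H.~Zhang \cite{Z1}.
In \cite{Z2}, Zhang expresses $\RR^\pm(s)$, with one tensor factor evaluated
on a finite-dimensional module, through these series. Milot \cite{M} computed
them in type $\mathsf A$. As recorded in \cite[\S1]{Z2}, a factorization of
the universal $R$--matrix itself remained unknown.

The main result of this paper (Theorem~\ref{ssec:main}) is such a
factorization, valid for all $\g$:
\begin{equation}\label{eq:intro}
\RR^-(s)=\prod_{(\beta,n)}^{\prec}
\exp\bigl(-\hbar\,\omega^-_{\beta,n}\otimes\omega^+_{\beta,n}(s)\bigr).
\end{equation}
The order $\prec$ and the vectors $\omega^\pm_{\beta,n}$ are given in closed
form. The theorem has the following consequences.
\begin{enumerate}\itemsep3pt
\item The order $\prec$ is normal, and the $\omega^\pm_{\beta,n}$ can be taken
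to be the iterated commutators attached to it. So the Khoroshkin--Tolstoy
factorization holds for $\prec$ in the Yangian double, and one obtains dual
PBW bases of $Y^-_\hbar(\g)$ and its restricted dual (\S\ref{ssec:KT}).
\item Formula \eqref{eq:intro} depends on freely chosen interpolation points.
Given a finite-dimensional module, they can be chosen so that the product
becomes finite on it (\S\ref{ssec:fd}).
\item Milot's formula for the Theta series extends to all minuscule coweights,
and has an analogue with four factors for the coroot of the highest root
outside types $\mathsf A$ and $\mathsf C$ (\S\ref{ssec:theta}).
\end{enumerate}

The idea is to remove the nodes of the Dynkin diagram one at a time. Each
node contributes the product of all translates of a single element $\Theta$
along the corresponding fundamental coweight. Iterated translations already
appear in \cite[\S5]{KT}, and $\Theta^{-1}$ is a value of a Theta series. The
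difficulty is to compute $\Theta$. We only need it for one node of each
connected diagram, and there is always a node whose parabolic subalgebra has
abelian or Heisenberg nilradical. For such a node we obtain $\Theta$ by
inverting the contravariant form of a module over a shifted Yangian. The
Heisenberg case is the one that reaches $\mathsf E_8$, $\mathsf F_4$ and
$\mathsf G_2$.

\smallskip
\noindent{\bf Outline of the paper.} Section~\ref{sec:back} collects the facts
about Yangians that we use. In Section~\ref{sec:main} we state the product
formula and reduce it to one identity for $\Theta$, which is proved in
Section~\ref{sec:step}. Section~\ref{sec:concl} contains the consequences
listed above and a comparison with quantum affine algebras.

\section{Background on Yangians}\label{sec:back}

\subsection{}\label{ssec:g}
Fix a triangular decomposition $\g=\fn^-\oplus\h\oplus\fn^+$, with simple roots
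$\{\alpha_i\}_{i\in\bfI}$, simple coroots $\{h_i\}_{i\in\bfI}$ and positive roots
$\Phi_+$. Put $\sfQ_+=\sum_i\N\alpha_i$. Let $(\cdot,\cdot)$ be a
non--degenerate invariant form for which $d_i=(\alpha_i,\alpha_i)/2$ is
positive for all $i$. We impose no further normalization, so that we may pass
freely to subdiagrams. We write $\{a,b\}=ab+ba$.

\subsection{The Yangian \cite{D2}}\label{ssec:Y}
For $\hbar\in\C^\times$, the algebra $Y=\Yhg$ has generators
$x^\pm_{i,r},\xi_{i,r}$ ($i\in\bfI$, $r\in\N$) and relations
\begin{enumerate}[label=(Y\arabic*)]\itemsep3pt
\item $[\xi_{i,r},\xi_{k,t}]=0$,
\item $[\xi_{i,0},x^\pm_{k,t}]=\pm(\alpha_i,\alpha_k)x^\pm_{k,t}$,
\item $[\xi_{i,r+1},x^\pm_{k,t}]-[\xi_{i,r},x^\pm_{k,t+1}]
=\pm\frac\hbar2(\alpha_i,\alpha_k)\{\xi_{i,r},x^\pm_{k,t}\}$,
\item\label{Y4} $[x^\pm_{i,r+1},x^\pm_{k,t}]-[x^\pm_{i,r},x^\pm_{k,t+1}]
=\pm\frac\hbar2(\alpha_i,\alpha_k)\{x^\pm_{i,r},x^\pm_{k,t}\}$,
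\item\label{Y5} $[x^+_{i,r},x^-_{k,t}]=\delta_{ik}\xi_{i,r+t}$,
\item\label{Y6} $\sum_{\pi\in\mathfrak S_m}
\ad(x^\pm_{i,r_{\pi(1)}})\cdots\ad(x^\pm_{i,r_{\pi(m)}})\,x^\pm_{k,t}=0$,
where $i\neq k$ and $m=1-\alpha_k(h_i)$.
\end{enumerate}
Let $Y^\pm$ and $Y^0$ be the subalgebras generated by the $x^\pm_{i,r}$ and by
the $\xi_{i,r}$. Filter $Y$ by placing $x^\pm_{i,r}$ and $\xi_{i,r}$ in level
$r$. The PBW theorem states that
\[
\gr Y=U(\g[z]),\qquad \gr Y^\pm=U(\fn^\pm[z]),
\]
and that \ref{Y4} and \ref{Y6} are defining relations for $Y^\pm$; see
\cite{L}, \cite[Prop.~2.2]{GRW} and \cite[\S2]{GTL1}. Level $0$ is $U(\g)$, with
$\xi_{i,0}=d_ih_i$. The weight spaces for $\ad\h$ are denoted by $Y_\gamma$.

Let $\dagger$ be the anti--involution of $Y$ which fixes $\xi_{i,r}$ and
exchanges $x^+_{i,r}$ with $x^-_{i,r}$. Choose root vectors $x^\pm_\beta\in\g$,
for $\beta\in\Phi_+$, such that
\[
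x^-_\beta=(x^+_\beta)^\dagger,\qquad (x^+_\beta,x^-_\beta)=1,\qquad
x^\pm_{\alpha_i}=x^\pm_{i,0}.
\]

\subsection{The maps $\Top$ and $J$}\label{ssec:J}
Define a linear map $\Top:\h\to Y^0$ by
$\Top(d_ih_i)=\xi_{i,1}-\frac\hbar2\xi_{i,0}^2$. It satisfies
$[\Top(h),x^\pm_{i,r}]=\pm\alpha_i(h)x^\pm_{i,r+1}$. By \cite{D2} and
\cite[Thm.~2.6]{GRW}, there is a linear map $J:\g\to Y$ such that, for
$x,x'\in\g$ and $h\in\h$,
\begin{equation}\label{eq:J}
[x,J(x')]=J([x,x']),\qquad J(h)=\Top(h)+\tfrac\hbar4\kappa(h),
\end{equation}
where $\kappa(h)=\sum_{\beta\in\Phi_+}\beta(h)\{x^+_\beta,x^-_\beta\}$.

\subsection{Shifts and translations}\label{ssec:sigma}
For $g=\sum_rg_rz^r\in\C[z]$, put $x_i^\pm[g]=\sum_rg_rx^\pm_{i,r}$. The shift
automorphism $\tau_a$ of $Y$ sends $x_i^\pm[g(z)]$ to $x_i^\pm[g(z+a)]$. It
fixes $\g$ and sends $\Top(h)$ to $\Top(h)+ah$.

The relations \ref{Y4} and \ref{Y6} are multilinear in the polynomials $g$.
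Hence, for $j\in\bfI$ and $\phi\in\C[z]$, there is an algebra endomorphism
$\sigma_{j,\phi}$ of $Y^\pm$ given by
\[
\sigma_{j,\phi}(x_j^\pm[g])=x_j^\pm[\phi g],\qquad
\sigma_{j,\phi}(x_i^\pm[g])=x_i^\pm[g]\quad(i\neq j).
\]
We abbreviate $\sigma_{j,z}$ to $\sigma_j$, as in \cite[\S2]{GTL1}. These maps
commute with $\ad\Top(h)$, and
\[
\sigma_{j,\phi}\,\sigma_{j,\psi}=\sigma_{j,\phi\psi},\qquad
\tau_a\,\sigma_{j,\phi(z)}=\sigma_{j,\phi(z+a)}\,\tau_a .
\]
We also allow $\phi\in\C[z]\lau{s^{-1}}$. Then $\sigma_{j,\phi}$ acts on each
space $Y^\pm_{\pm\gamma}\lau{s^{-1}}$, and so on either tensor factor of the
algebra
\[
\YY=\prod_{\gamma\in\sfQ_+}(Y^-_{-\gamma}\otimes Y^+_\gamma)\lau{s^{-1}}.
\]
Rational functions of $z-s$ are always expanded in powers of $s^{-1}$.

\subsection{Intertwining equation}\label{ssec:IE}
For $h\in\h$, set
\[
\DD(h;s)=\ad\bigl(\Top(h)\otimes1+1\otimes\Top(h)+sh\otimes1\bigr),\qquad
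\sfr(h)=-\hbar\sum_{\beta\in\Phi_+}\beta(h)\,x^-_\beta\otimes x^+_\beta .
\]
According to \cite[Thm.~4.1]{GTLW}, in the form given in \cite[\S2]{AGW}, the
series $\RR^-(s)$ belongs to $\YY\cap(Y^-\otimes Y^+)\pow{s^{-1}}$, its
component for $\gamma=0$ is $1\otimes1$, and
\begin{equation}\label{eq:IE}
\DD(h;s)\cdot\RR^-(s)=\RR^-(s)\,\sfr(h)\qquad\text{for all }h\in\h .
\end{equation}
The proof of the main theorem uses nothing else about $\RR^-(s)$. On tensors
of total weight zero we have
\begin{equation}\label{eq:tauD}
(\tau_a\otimes\tau_b)\circ\DD(h;0)=\DD(h;a-b)\circ(\tau_a\otimes\tau_b).
\end{equation}

\begin{lem}
If $\gamma(h)\neq0$, then $\DD(h;s)$ is injective on
$(Y_{-\gamma}\otimes Y_\gamma)\lau{s^{-1}}$, and $\DD(h;0)$ is injective on
$Y_{-\gamma}\otimes Y_\gamma$.
\end{lem}
\begin{proof}
On this space $\DD(h;s)=\DD(h;0)-s\gamma(h)$. The first claim follows by looking
at the highest power of $s$. The second follows from the first and
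\eqref{eq:tauD} with $(a,b)=(s,0)$.
\end{proof}

\subsection{A shifted Yangian}\label{ssec:shifted}
Take $\hbar=1$, fix $j\in\bfI$, and let $\lambda$ be the $j$th fundamental
coweight. The shifted Yangian $Y_{-\lambda}$ has the same generators and
relations as $Y$, except that \ref{Y5} is replaced by
\[
[x^+_{i,r},x^-_{k,t}]=\delta_{ik}\,\xi_{i,r+t-\delta_{ij}},\qquad
\text{where }\xi_{j,-1}=1 .
\]
(We have reindexed the usual Cartan generators.) The natural maps from $Y^\pm$
and $Y^0$ to $Y_{-\lambda}$ give an isomorphism of vector spaces
\begin{equation}\label{eq:tri}
Y^+\otimes Y^0\otimes Y^-\xrightarrow{\ \sim\ }Y_{-\lambda};
\end{equation}
see \cite[\S3]{FKPRW} and \cite[\S2]{HZ}. The relations show that
$Y_{-\lambda}$ carries the following maps.
\begin{itemize}\itemsep3pt
\item The anti--involution $\dagger$.
\item Two homomorphisms $\iota_\pm:Y\to Y_{-\lambda}$, where $\iota_\pm$ is
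$\sigma_j$ on $Y^\pm$ and the identity on $Y^0$ and $Y^\mp$.
\item An anti--involution $\rho$, given by
\[
x^+_{i,r}\mapsto(-1)^{r+1}x^+_{i,r},\qquad
\xi_{i,r}\mapsto(-1)^{r+1}\xi_{i,r},\qquad
x^-_{i,r}\mapsto(-1)^{r+1+\delta_{ij}}x^-_{i,r}.
\]
\end{itemize}
Applying $\rho$ shows that \eqref{eq:tri} is equivalent to the same statement
with the three factors in the opposite order.

\section{The product formula for $\RR^-(s)$}\label{sec:main}

\subsection{Admissible nodes}\label{ssec:adm}
Suppose for the moment that $\g$ is simple, with highest root $\theta$. Let
$j\in\bfI$, with fundamental coweight $\lambda$. We call $j$
\begin{itemize}\itemsep3pt
\item \emph{abelian} if $\theta(\lambda)=1$;
\item \emph{Heisenberg} if $\lambda$ is the coroot $\theta^\vee$ and $\alpha_j$
has the same length as $\theta$;
\end{itemize}
and \emph{admissible} in either case. There is an abelian node unless $\g$ has
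type $\mathsf E_8$, $\mathsf F_4$ or $\mathsf G_2$. In these three types, the
neighbour of the affine node is Heisenberg.

Put $\Phi_1=\{\beta\in\Phi_+:\beta(\lambda)=1\}$. If $j$ is Heisenberg, then
$\theta$ is the only root with $\beta(\lambda)\geq2$, the map
$\beta\mapsto\theta-\beta$ preserves $\Phi_1$, and $\theta(h_j)=1$. This map
therefore exchanges the two sets
\[
\sfP=\{\beta\in\Phi_1:\beta(h_j)\geq1\},\qquad
\sfP'=\{\beta\in\Phi_1:\beta(h_j)\leq0\}.
\]
In this case, write $[x^+_{\alpha_j},x^+_{\theta-\alpha_j}]=Nx^+_\theta$ and
define
\begin{equation}\label{eq:ypm}
y^+=N^{-1}\bigl[x^+_{\alpha_j},\,\sigma_j(x^+_{\theta-\alpha_j})\bigr],\qquad
y^-=N^{-1}\bigl[x^-_{\theta-\alpha_j},\,\sigma_j(x^-_{\alpha_j})\bigr].
\end{equation}
The symbol of $y^\pm$ is $x^\pm_\theta z$, and $\tau_a(y^\pm)=y^\pm+ax^\pm_\theta$.

Now let $\g$ be semisimple. Given an enumeration $\bfI=\{1,\dots,\ell\}$, let
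$\g_{(k)}\subset\g$ be the simple subalgebra whose diagram is the connected
component of $k$ in $\{k,\dots,\ell\}$. \emph{We fix an enumeration such that
$k$ is an admissible node of $\g_{(k)}$ for every $k$.} One exists, because
every connected diagram has an admissible node. The objects attached above to
the pair $(\g_{(k)},k)$ are denoted by $\theta_k$, $\lambda_k$ and $y_k^\pm$.
Note that $\alpha_i(\lambda_k)=\delta_{ik}$ for all $i\geq k$.

\subsection{Total order}\label{ssec:order}
Let $\Sigma=\Phi_+\times\N$, where $(\beta,n)$ stands for the affine root
$-\beta+n\delta$. For $\beta=\sum_ic_i\alpha_i\in\Phi_+$, let $k=k(\beta)$ be the
least index with $c_k\neq0$, and put $m=m(\beta)=c_k$. Then $\beta$ is a root of
$\g_{(k)}$. We have $m=1$, except when $k$ is Heisenberg and $\beta=\theta_k$,
in which case $m=2$. Set
\[
\sfv(\beta,n)=\Bigl(k,\ \frac nm,\ -\frac{\beta(h_k)}m,\
\frac{c_1}m,\dots,\frac{c_\ell}m\Bigr).
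\]
The map $\sfv$ is injective. We declare that $\nu\prec\nu'$ when $\sfv(\nu)$ is
lexicographically \emph{greater} than $\sfv(\nu')$. In an ordered product,
factors with $\prec$--smaller index stand on the left.

\begin{lem}
The order $\prec$ is normal: if $\nu$, $\nu'$ and $\nu+\nu'$ are in $\Sigma$,
then $\nu+\nu'$ lies between $\nu$ and $\nu'$. Moreover,
$(\beta,n+1)\prec(\beta,n)$.
\end{lem}
\begin{proof}
Let $\nu=(\beta,n)$ and $\nu'=(\beta',n')$. If $k(\beta)=k(\beta')$, then
$\sfv(\nu+\nu')$ is a convex combination of $\sfv(\nu)$ and $\sfv(\nu')$ with
positive coefficients. If $k=k(\beta)<k(\beta')$, then $\beta'(h_k)\leq0$, so
all entries of $\sfv(\nu+\nu')-\sfv(\nu)$ are non--negative. In that case the
first entry of $\sfv(\nu')$ also exceeds that of $\sfv(\nu+\nu')$. The last
claim is clear.
\end{proof}

\subsection{Root vectors}\label{ssec:vectors}
For each $k\in\bfI$ choose any sequence $a_{k,0},a_{k,1},\dots$ of complex
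numbers; the basic choice is $a_{k,r}=0$. Put
\[
\pi_{k,n}(z)=\prod_{r=0}^{n-1}(z-a_{k,r}),\qquad
\sigma^-_{k,n}=\sigma_{k,\pi_{k,n}(z)},\qquad
\sigma^+_{k,n}=\sigma_{k,\,1/\pi_{k,n}(z-s)}.
\]
Let $\beta\in\Phi_+$ and $k=k(\beta)$. If $m(\beta)=1$, define
\begin{equation}\label{eq:om1}
\omega^-_{\beta,n}=\sigma^-_{k,n}(x^-_\beta),\qquad
\omega^+_{\beta,n}(s)=\sigma^+_{k,n+1}(x^+_\beta).
\end{equation}
If $m(\beta)=2$, define
\begin{equation}\label{eq:om2}
\begin{aligned}
\omega^-_{\beta,2n}&=\sigma^-_{k,n}(x^-_\beta),&
\omega^+_{\beta,2n}(s)&=\sigma^+_{k,n+1}\bigl(y_k^+-(s+a_{k,n})x^+_\beta\bigr),\\
\omega^-_{\beta,2n+1}&=\sigma^-_{k,n}\bigl(y_k^--a_{k,n}x^-_\beta\bigr),&
\omega^+_{\beta,2n+1}(s)&=\sigma^+_{k,n+1}(x^+_\beta).
\end{aligned}
\end{equation}
In all cases $\omega^-_{\beta,n}\in Y^-_{-\beta}$ has symbol $x^-_\beta z^n$, and
$\omega^+_{\beta,n}(s)\in s^{-n-1}Y^+_\beta\pow{s^{-1}}$. In particular, modulo
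any power of $s^{-1}$, only finitely many factors of the product below differ
from $1$.

\subsection{Main theorem}\label{ssec:main}

\begin{thm}
Let $\g$ be any complex semisimple Lie algebra. For every enumeration as in
\S\ref{ssec:adm} and every choice of the numbers $a_{k,r}$,
\begin{equation}\label{eq:main}
\RR^-(s)=\prod_{(\beta,n)\in\Sigma}^{\prec}
\exp\bigl(-\hbar\,\omega^-_{\beta,n}\otimes\omega^+_{\beta,n}(s)\bigr).
\end{equation}
\end{thm}

\begin{proof}[{\sc Proof}]
Let $\Pi_k$ be the ordered product of the factors with $k(\beta)=k$, so that
the right--hand side is $\Pi_\ell\cdots\Pi_1$. The argument has three steps.
\begin{enumerate}\itemsep4pt
\item In \S\ref{ssec:step} we attach to an admissible node a finite product of
exponentials $\Theta$, and state an identity for $\DD(\lambda;0)\cdot\Theta$. Its
proof occupies Section~\ref{sec:step}.
\item In \S\ref{ssec:tele} we write $\Pi_k$ as a product of translates of
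$\Theta$. The identity then telescopes, and $\Pi_k$ solves the intertwining
equation of $\g_{(k)}$ for $h=\lambda_k$.
\item In \S\ref{ssec:levi} we show that these $\ell$ equations force
$\RR^-(s)=\Pi_\ell\cdots\Pi_1$.\qedhere
\end{enumerate}
\end{proof}

\subsection{The translation identity}\label{ssec:step}
Let $\g$ be simple and $j$ admissible, and use the notation of
\S\ref{ssec:adm}. For $S\subset\Phi_+$, put
$\Omega_S=\sum_{\beta\in S}x^-_\beta\otimes x^+_\beta$. Define $\Theta\in\YY$ by
\begin{equation}\label{eq:Theta}
\Theta=\begin{cases}
e^{-\hbar\Omega_{\Phi_1}}&\text{if $j$ is abelian},\\[3pt]
e^{-\hbar\,y^-\otimes x^+_\theta}\;e^{-\hbar\Omega_{\sfP'}}\;
e^{-\hbar\,x^-_\theta\otimes y^+}\;e^{-\hbar\Omega_{\sfP}}
&\text{if $j$ is Heisenberg}.
\end{cases}
\end{equation}

\begin{prop}
Set $\sfr'=(\id\otimes\sigma_j)(\sfr(\lambda))$ and
$\sfr''=(\sigma_j\otimes\id)(\sfr(\lambda))$. Then
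\begin{equation}\label{eq:step}
\DD(\lambda;0)\cdot\Theta=\Theta\,\sfr'-\sfr''\,\Theta .
\end{equation}
\end{prop}

\subsection{Telescoping}\label{ssec:tele}
Fix $k$, and let $\Theta_k$ be the element \eqref{eq:Theta} of the pair
$(\g_{(k)},k)$. We view it, and the identity \eqref{eq:step}, inside $\YY$ by
means of the natural homomorphism $Y_\hbar(\g_{(k)})\to\Yhg$. Put
\begin{gather*}
\psi_n=(\sigma^-_{k,n}\circ\tau_{-a_{k,n}})\otimes
(\sigma^+_{k,n+1}\circ\tau_{-s-a_{k,n}}),\qquad F_n=\psi_n(\Theta_k),\\
\sfr_{k,n}=-\hbar\sum_{k(\beta)=k}m(\beta)\,
\sigma^-_{k,n}(x^-_\beta)\otimes\sigma^+_{k,n}(x^+_\beta).
\end{gather*}
Compare \eqref{eq:Theta} with \eqref{eq:om1} and \eqref{eq:om2}. The summands of
each $\Omega_S$ in \eqref{eq:Theta} commute with one another. In the Heisenberg
case, the third entry of $\sfv$ is $\geq0$ on $\sfP'$, equals $-\frac12$ at
$\theta_k$, and is $\leq-1$ on $\sfP$. It follows that $F_n$ is the ordered
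product of the factors of $\Pi_k$ whose index $(\beta,n')$ satisfies
$n\leq n'/m(\beta)<n+1$. Thus $\Pi_k=\lim_{n}F_{n-1}\cdots F_1F_0$.

By \S\ref{ssec:sigma}, the homomorphism $\psi_n$ sends $\sfr'$ to $\sfr_{k,n}$ and
$\sfr''$ to $\sfr_{k,n+1}$. Applying it to \eqref{eq:step} and using
\eqref{eq:tauD}, we find
\[
\DD(\lambda_k;s)\cdot F_n=F_n\,\sfr_{k,n}-\sfr_{k,n+1}F_n .
\]
Since $\DD(\lambda_k;s)$ is a derivation,
\[
\DD(\lambda_k;s)\cdot(F_{n-1}\cdots F_0)
=F_{n-1}\cdots F_0\,\sfr_{k,0}-\sfr_{k,n}\,F_{n-1}\cdots F_0 .
\]
The last term is divisible by $s^{-n}$. Letting $n\to\infty$ gives
\begin{equation}\label{eq:Pi}
\DD(\lambda_k;s)\cdot\Pi_k=\Pi_k\,\sfr_{k,0}.
\end{equation}

\subsection{Removing a node}\label{ssec:levi}
Discarding the components whose weight $\gamma$ involves one of
$\alpha_1,\dots,\alpha_{k-1}$ defines an algebra endomorphism of $\YY$, which
commutes with each $\DD(h;s)$. Let $R_k$ be the image of $\RR^-(s)$, so that
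$R_1=\RR^-(s)$ and $R_{\ell+1}=1$. The image of \eqref{eq:IE} for $h=\lambda_k$ is
\[
\DD(\lambda_k;s)\cdot R_k=R_k\,\sfr_{k,0}.
\]
We also have $\DD(\lambda_k;s)\cdot R_{k+1}=0$, because $\alpha_i(\lambda_k)=0$
for $i>k$. By \eqref{eq:Pi}, the difference $Z=R_k-R_{k+1}\Pi_k$ satisfies
$\DD(\lambda_k;s)\cdot Z=Z\,\sfr_{k,0}$. Moreover, $Z$ has no component with
$\gamma(\lambda_k)=0$. A non--zero component of $Z$ of least height would be
annihilated by $\DD(\lambda_k;s)$, contrary to Lemma~\ref{ssec:IE}. Hence
$R_k=R_{k+1}\Pi_k$ for every $k$, and $\RR^-(s)=\Pi_\ell\cdots\Pi_1$.

\section{Proof of the translation identity}\label{sec:step}

In this section $\g$ is simple, $j$ is admissible and $\sigma=\sigma_j$. The
\emph{degree} of an element of $Y^\pm_{\pm\gamma}$, or of
$Y^-_{-\gamma}\otimes Y^+_\gamma$, is $\gamma(\lambda)$. We introduce a small
subalgebra $A\subset Y^+$ with a non--degenerate symmetric form, show that the
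canonical tensor of this form satisfies \eqref{eq:step}, and then identify that
tensor with $\Theta$.

\subsection{Notation}\label{ssec:not}
Put $d=(\theta,\theta)/2$ and $\eta=d\hbar$. The elements
$d^{-1/2}\eta^{-r}x^\pm_{i,r}$ and $d^{-1}\eta^{-r}\xi_{i,r}$ satisfy the
relations of the Yangian with $\hbar=1$ and $(\theta,\theta)=2$. Passing to them
multiplies $x^\pm_\beta$ by $d^{-1/2}$, $y^\pm$ by $d^{-1/2}\eta^{-1}$,
$\Top(\lambda)$ by $\eta^{-1}$, and $\sigma$ by $\eta^{-n}$ in degree $n$. Now
apply the automorphism of $\YY$ which is $\eta^n$ in degree $n$. The normalized
version of \eqref{eq:step} becomes $\eta^{-1}$ times the general one. We may
therefore assume that
\[
\hbar=1,\qquad(\theta,\theta)=2 .
\]

Let $\fl$ be the centralizer of $\lambda$ in $\g$, with dual bases $\{X_c\}$ and
$\{X^c\}$. Let $V$ be the span of the $x^+_\beta$ with $\beta\in\Phi_1$, and $\fu$
the span of those with $\beta(\lambda)>0$. Then $V$ is an irreducible
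$\fl$--module with lowest weight vector $x^+_{j,0}$. Let $D$ be the derivation
$\pm\ad\Top(\lambda)$ of $Y^\pm$. It commutes with $\dagger$, it agrees with
$\sigma$ in degree one, and $\DD(\lambda;0)=\id\otimes D-D\otimes\id$. Note that
$\Top(\lambda)$ commutes with $\fl$.

If $j$ is Heisenberg, put
\[
e=x^+_\theta,\qquad f=x^-_\theta,\qquad y=\tfrac12D(e).
\]
Then $[e,f]=\lambda$, and $[v,w]=\langle v,w\rangle e$ defines a symplectic form
on $V$. For $\beta\in\Phi_1$, let
$N_\beta=\langle x^+_\beta,x^+_{\theta-\beta}\rangle$. Invariance of
$(\cdot,\cdot)$ gives $[x^-_\beta,e]=N_\beta x^+_{\theta-\beta}$, and bracketing
with $x^+_\beta$ gives $N_\beta^2=(\beta,\theta)=1$. Changing the signs of the
root vectors indexed by $\sfP'$ does not affect \eqref{eq:step}, so we assume
that $N_\beta=1$ on $\sfP$. Let $p_1,p_2,\dots$ be the vectors $x^+_\beta$ with
$\beta\in\sfP$, where $p_1=x^+_{j,0}$, and let $q_1,q_2,\dots$ be the corresponding
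vectors $x^+_{\theta-\beta}$. In $\g$ we have
\begin{equation}\label{eq:pq}
[p_a,q_b]=\delta_{ab}e,\quad[p_a,p_b]=[q_a,q_b]=0,\quad
[p_a^\dagger,e]=q_a,\quad[q_a^\dagger,e]=-p_a .
\end{equation}
Finally, set $\mu=\frac14\sum_a\{p_a,q_a\}$.

If $j$ is abelian, we put $e=f=y=0$ and $\langle\cdot,\cdot\rangle=0$.
Statements about $\theta$, $p_a$, $q_a$ and $y^\pm$ are then to be omitted.

\subsection{Commutation relations}\label{ssec:comm}
Let $\NN\subset Y^+$ be the subalgebra generated by the spaces
$\sigma^r(V)=D^r(V)$, $r\geq0$. It is stable under $D$ and $\ad\fl$. We claim that
\begin{equation}\label{eq:grN}
\gr\NN=U(\fu[z]).
\end{equation}
The inclusion $\supset$ holds because $V[z]$ generates $\fu[z]$. Conversely,
$\gr\NN$ is an $\fl$--stable subspace of $U(\fn^+[z])$, on which $\fl$ acts
locally finitely. It is therefore also contained in $U(w(\fn^+)[z])$, where $w$
is the longest element of the Weyl group of $\fl$. As $\fn^+\cap w(\fn^+)=\fu$,
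the claim follows. In particular, $\NN\cap U(\g)=U(\fu)$.

\begin{lem}
For $v,w\in V$, the following hold.
\begin{enumerate}[label=\upshape(\alph*)]\itemsep3pt
\item $[y,v]=\frac12ev$ and $[y,e]=e^2$.
\item $[\sigma(v),w]=\langle v,w\rangle y+\frac14\sum_c\{[X_c,v],[X^c,w]\}$.
\item $[y,\sigma(v)]+\frac14\{v,y\}\in U(\fu)$.
\item $y^+=y+\mu$ and $y^-=(y-\mu)^\dagger$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\kappa=\kappa(\lambda)=2\{e,f\}+\sum_{\beta\in\Phi_1}\{x^+_\beta,x^-_\beta\}$.
By \eqref{eq:pq}, the last sum commutes with $e$, so
$[\kappa,e]=-2\{e,\lambda\}$. Invariance of the form gives
\begin{gather*}
\sum_{\beta\in\Phi_1}[x^+_\beta,v]\otimes x^-_\beta=-e\otimes[f,v],\\
\sum_{\beta\in\Phi_1}x^+_\beta\otimes[x^-_\beta,v]=-\sum_c[X_c,v]\otimes X^c .
\end{gather*}
Together with \eqref{eq:J}, this yields
\begin{gather}
y=J(e)+\tfrac14\{e,\lambda\},\qquad\sigma(v)=J(v)-\tfrac14[\kappa,v],
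\label{eq:yJ}\\
[\kappa,v]=\{e,[f,v]\}-\sum_c\{[X_c,v],X^c\}.\label{eq:kv}
\end{gather}

(a) This follows from \eqref{eq:yJ}, since $J(e)$ commutes with $\fu$.

(b) We have $[[X_c,v],w]=(X_c,[[f,w],v])\,e$. Hence \eqref{eq:kv} gives
\[
[[\kappa,v],w]=\bigl\{e,[[f,v],w]-[[f,w],v]\bigr\}-\sum_c\{[X_c,v],[X^c,w]\}.
\]
The first term is $\{e,[f,[v,w]]\}=-\langle v,w\rangle\{e,\lambda\}$. Now use
\eqref{eq:yJ} and $[J(v),w]=\langle v,w\rangle J(e)$.

(c) We may assume that $j$ is Heisenberg. Let $K\subset\Lambda^2\g$ be the
preimage of $U(\g)$ under $x\wedge x'\mapsto[J(x),J(x')]$. It is a
$\g$--submodule. For $h,h'\in\h$, the commutator $[J(h),\kappa(h')]$ is symmetric
in $h$ and $h'$. So $[\Top(h),\Top(h')]=0$ implies that $h\wedge h'\in K$. Given
$\beta\in\Phi_1$, choose $h,h'$ with $\theta(h)=\beta(h')=1$ and
$\theta(h')=\beta(h)=0$. Then
$\ad(x^+_\beta)\ad(e)(h\wedge h')=e\wedge x^+_\beta$. This shows that
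$[J(e),J(v)]\in U(\g)$.

Since $[X^c,e]=(X^c,\lambda)e$, equation \eqref{eq:kv} gives
$[J(e),[\kappa,v]]=\{e,J(v)\}+\{v,J(e)\}$. Thus, modulo $U(\g)$,
\[
[y,\sigma(v)]\equiv-\tfrac14\bigl(\{e,J(v)\}+\{v,J(e)\}\bigr)
+\tfrac14\{e,J(v)\}\equiv-\tfrac14\{v,y\}.
\]
Both ends lie in $\NN$, and $\NN\cap U(\g)=U(\fu)$.

(d) Take $v=p_1$ and $w=q_1$ in (b). As $p_1$ is a lowest weight vector and
$(\alpha_j,\theta-\alpha_j)=-1$, the sum over $c$ equals
\[
-\{p_1,q_1\}+\sum_\gamma\{[x^+_\gamma,p_1],[x^-_\gamma,q_1]\},
\]
where $\gamma$ runs over the positive roots of $\fl$ such that $\alpha_j+\gamma$
is a root. For such $\gamma$ we have $(\gamma,\alpha_j)=-1$, because $\alpha_j$ is
long and $\alpha_j-\gamma$ is not a root. So $\alpha_j+\gamma\in\sfP$. Conversely,
if $\beta\in\sfP$ and $\beta\neq\alpha_j$, then $\beta-\alpha_j$ is a positive root
of $\fl$. Furthermore,
\[
\langle[x^+_\gamma,p_1],[x^-_\gamma,q_1]\rangle
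=-\langle[x^-_\gamma,[x^+_\gamma,p_1]],q_1\rangle=(\gamma,\alpha_j)=-1 .
\]
The sum over $c$ is therefore $-\sum_a\{p_a,q_a\}$, and $[\sigma(p_1),q_1]=y-\mu$.
Since $[\sigma(p_1),q_1]+[p_1,\sigma(q_1)]=D(e)=2y$, we also get
$[p_1,\sigma(q_1)]=y+\mu$. Now compare with \eqref{eq:ypm}.
\end{proof}

Let $A\subset\NN$ be the subalgebra generated by $V$ and $y$. By (a) and the PBW
theorem, $A=\bigoplus_{n\geq0}U(\fu)y^n$, and $A$ is finite-dimensional in each
degree. By (b) and (c), $\ad\sigma(V)$ preserves $A$. As $V$ generates $\fu$,
\begin{equation}\label{eq:norm}
[\sigma(\fu),A]\subset A .
\end{equation}

\subsection{Derivations of $A$}\label{ssec:der}
Regard $Y^\pm$ as subalgebras of $Y_{-\lambda}$. For $\beta(\lambda)>0$ and
$a\in A$, put
\[
\partial_\beta(a)=[a,x^-_\beta],
\]
the commutator being taken in $Y_{-\lambda}$. We also write $\partial_{p_a}$ or
$\partial_{q_a}$ for $\partial_\beta$ when $x^+_\beta$ is $p_a$ or $q_a$.

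\begin{lem}
\hfill
\begin{enumerate}[label=\upshape(\alph*)]\itemsep3pt
\item Each $\partial_\beta$ is a derivation of $A$. For $x^+_\gamma\in V$,
\[
\partial_\beta(x^+_\gamma)=\delta_{\beta\gamma},\quad\partial_\beta(e)=0,\quad
\partial_{p_a}(y)=-\tfrac12q_a,\quad\partial_{q_a}(y)=\tfrac12p_a,\quad
\partial_\theta(y)=1 .
\]
\item The common kernel of the $\partial_\beta$, $\beta\in\Phi_1$, is $\C[e]$.
\item For every $a\in A$, the following element lies in $A$:
\[
H(a)=D(a)-\sum_{\beta(\lambda)>0}\beta(\lambda)\,
\partial_\beta(a)\,\sigma(x^+_\beta).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) The maps $\iota_\pm$ agree on $\fl$, while $\iota_-$ fixes $V$ and $\iota_+$
fixes $V^\dagger$. Hence the map
\[
V\otimes V^\dagger\to Y_{-\lambda},\qquad v\otimes u\mapsto[v,u]-(v,u)
\]
is $\fl$--equivariant. It vanishes on $x^+_{j,0}\otimes x^-_{j,0}$. This tensor
generates $V\otimes V^\dagger$, being the product of a lowest and a highest
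weight vector. So $[v,u]=(v,u)$ in $Y_{-\lambda}$, and consequently $[e,u]=0$.
Applying $\ad\Top(\lambda)$ to the last relation gives
\[
2[y,u]=[e,\sigma(u)]=\iota_-([e,u]_\g),
\]
where $[\cdot,\cdot]_\g$ is the bracket of $\g$. With \eqref{eq:pq}, this proves
the formulae for $\beta\in\Phi_1$. Since $f=[q_1^\dagger,p_1^\dagger]$, we have
$\partial_\theta=[\partial_{p_1},\partial_{q_1}]$, which gives the remaining ones.

(b) An element of the common kernel is annihilated by $\partial_\theta$, so it
lies in $U(\fu)$. On ordered monomials in $U(\fu)$, the $\partial_\beta$ with
$\beta\in\Phi_1$ act as partial derivatives.

(c) By \eqref{eq:norm}, the elements $a$ with $H(a)\in A$ form a subalgebra. It
contains $V$, on which $H$ vanishes. It remains to treat $y$. Below, $\equiv$
means equality modulo the subspace $A$.

Both $D(y)$ and $2\sigma(e)$ have symbol $2ez^2$. So $H(y)$ is an element of
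$\NN$ of degree $2$ and filtration level at most $1$. By \eqref{eq:grN}, there are
$w_\beta\in V$ with $H(y)\equiv\sum_{\beta\in\Phi_1}w_\beta\,\sigma(x^+_\beta)$.
Using \eqref{eq:norm}, we get for $v\in V$
\begin{equation}\label{eq:Hy}
[H(y),v]\equiv\sum_{\beta\in\Phi_1}\langle w_\beta,v\rangle\,e\,\sigma(x^+_\beta).
\end{equation}
On the other hand, apply $D$ and $\partial_\beta$ to $[y,v]=\frac12ev$. This gives
\[
[D(y),v]\equiv\tfrac12e\,\sigma(v),\qquad
[\partial_\beta(y),v]=\tfrac12e\,\partial_\beta(v).
\]
The definition of $H$ and \eqref{eq:norm} now show that $[H(y),v]\equiv0$. By the
PBW theorem, the elements $e\,\sigma(x^+_\beta)$ are linearly independent modulo
$A$. So \eqref{eq:Hy} forces $w_\beta=0$ for all $\beta$.
\end{proof}

\subsection{The contravariant form}\label{ssec:form}
Let $M$ be the $Y_{-\lambda}$--module generated by a vector $\mathsf m$ with the
relations $x^-_{i,r}\mathsf m=\xi_{i,r}\mathsf m=0$, for $i\in\bfI$ and $r\geq0$. By
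\eqref{eq:tri}, the map $a\mapsto a\mathsf m$ identifies $Y^+$ with $M$. For
$a,b\in Y^+$, let $B(a,b)$ be the coefficient of $\mathsf m$ in
$a^\dagger b\,\mathsf m$. As for any Verma module, $B$ is symmetric, distinct
weight spaces are orthogonal, and $x^\dagger$ is adjoint to $x$ for every
$x\in Y_{-\lambda}$. In particular, the radical of $B$ is a submodule.

\begin{lem}
For $a,b\in A$ and $\beta(\lambda)>0$, we have
\[
B(x^+_\beta a,b)=-B(a,\partial_\beta b),\qquad B(Ha,b)=B(a,Hb).
\]
Moreover, the restriction of $B$ to $A$ is non--degenerate.
\end{lem}

\begin{proof}
The first equation holds because
$x^-_\beta b\,\mathsf m=-\partial_\beta(b)\mathsf m$.

The element $\Top(\lambda)$ is fixed by $\dagger$ and annihilates $\mathsf m$, so
$D$ is self--adjoint. Next,
$[\sigma(x^+_{i,0}),x^-_{k,r}]=\delta_{ik}\xi_{i,r}$ in $Y_{-\lambda}$. The vector
$\sigma(x^+_{i,0})\mathsf m$ is thus annihilated by all $x^-_{k,r}$, and lies in the
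radical. Hence so does $Y^+\sigma(\fn^+)\mathsf m$. It follows that $H(a)-D(a)$ is
in the radical, which proves the second equation.

The radical of $B|_A$ is graded, and is stable under the $\partial_\beta$ by the
first equation. By Lemma~\ref{ssec:der}(b), a non--zero element of least degree in
it would be a multiple of some $e^n$, with $n=0$ in the abelian case. But
$B(e^n,y^n)=(-1)^nB(1,\partial_\theta^n\,y^n)=(-1)^nn!\neq0$.
\end{proof}

\begin{rem}
The simple quotient of $M$ is the lowest weight version of a negative
prefundamental module of Hernandez and Zhang \cite{HZ}. For quantum loop
algebras, Theta series are related to prefundamental modules in \cite[\S9]{Z1}.
\end{rem}

\subsection{The canonical tensor}\label{ssec:can}
Let $\{a_t\}$ and $\{b_t\}$ be bases of $A$ which consist of weight vectors and
are dual with respect to $B$. Set
\[
\Xi=\sum_ta_t^\dagger\otimes b_t\in\YY .
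\]
Since $B$ is symmetric, $\Xi$ is fixed by the anti--involution
$\ddagger:a\otimes b\mapsto b^\dagger\otimes a^\dagger$. Let
$\partial^\dagger_\beta=\dagger\circ\partial_\beta\circ\dagger$, a derivation of
$A^\dagger$. Lemma~\ref{ssec:form} gives the first of the equations
\begin{align}
(\id\otimes\partial_\beta)(\Xi)&=-\Xi\,(x^-_\beta\otimes1),\label{eq:d1}\\
(\partial^\dagger_\beta\otimes\id)(\Xi)&=-(1\otimes x^+_\beta)\,\Xi,\label{eq:d2}
\end{align}
and the second is its image under $\ddagger$. By \eqref{eq:d1} and the definition
of $H$,
\[
(\id\otimes D)(\Xi)-\Xi\,\sfr'=(\id\otimes H)(\Xi).
\]
The right--hand side is fixed by $\ddagger$, since $H$ is self--adjoint. The image
of the left--hand side under $\ddagger$ is $(D\otimes\id)(\Xi)-\sfr''\,\Xi$.
Therefore
\begin{equation}\label{eq:Xi}
\DD(\lambda;0)\cdot\Xi=\Xi\,\sfr'-\sfr''\,\Xi .
\end{equation}
It remains to prove that $\Xi=\Theta$.

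\subsection{Comparison with $\Theta$}\label{ssec:compare}
By Lemma~\ref{ssec:comm}(d), the components of $\Theta$ lie in $A^\dagger\otimes A$.

\smallskip
\noindent{\bf Claim.} The element $\Theta$ satisfies \eqref{eq:d1} and
\eqref{eq:d2} for all $\beta\in\Phi_1$.

\begin{proof}[Proof of the claim]
If $j$ is abelian, then $A$ is the polynomial algebra on $V$ and the claim is
clear. Let $j$ be Heisenberg, and write $\Theta=E_4E_3E_2E_1$ with
\begin{align*}
E_1&=\exp\Bigl(-\sum_ap_a^\dagger\otimes p_a\Bigr),&
E_2&=\exp\bigl(-f\otimes(y+\mu)\bigr),\\
E_3&=\exp\Bigl(-\sum_aq_a^\dagger\otimes q_a\Bigr),&
E_4&=\exp\bigl(-(y-\mu)^\dagger\otimes e\bigr).
\end{align*}
Lemmas~\ref{ssec:comm}(a) and \ref{ssec:der}(a) give
\begin{align*}
[y+\mu,p_a]&=0,&\partial_{p_a}(y+\mu)&=0,&\partial_{q_a}(y+\mu)&=p_a,\\
[y-\mu,q_a]&=0,&\partial_{q_a}(y-\mu)&=0,&\partial_{p_a}(y-\mu)&=-q_a .
\end{align*}
From \eqref{eq:pq} we obtain
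\begin{align*}
E_1(q_a^\dagger\otimes1)&=(q_a^\dagger\otimes1+f\otimes p_a)E_1,\\
E_3(1\otimes p_a)&=(1\otimes p_a+q_a^\dagger\otimes e)E_3 .
\end{align*}
The derivation $\id\otimes\partial_{p_a}$ annihilates $E_2,E_3,E_4$ and sends $E_1$
to $-E_1(p_a^\dagger\otimes1)$. Next,
\[
(\id\otimes\partial_{q_a})(\Theta)
=-E_4E_3E_2\,(q_a^\dagger\otimes1+f\otimes p_a)\,E_1
=-\Theta\,(q_a^\dagger\otimes1).
\]
This proves \eqref{eq:d1}. The derivation $\partial^\dagger_{q_a}\otimes\id$
annihilates $E_1,E_2,E_4$ and sends $E_3$ to $-(1\otimes q_a)E_3$, and $E_4$
commutes with $1\otimes V$. Finally, as $1\otimes p_a$ commutes with $E_2$,
\begin{align*}
(\partial^\dagger_{p_a}\otimes\id)(\Theta)
&=E_4\,(q_a^\dagger\otimes e)\,E_3E_2E_1-E_4E_3\,(1\otimes p_a)\,E_2E_1\\
&=-(1\otimes p_a)\,\Theta .
\end{align*}
This proves \eqref{eq:d2}.
\end{proof}

Put $G=\Xi\,\Theta^{-1}$. By \eqref{eq:d1} for $\Xi$ and $\Theta$, we have
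$(\id\otimes\partial_\beta)(G)=0$ for $\beta\in\Phi_1$. By
Lemma~\ref{ssec:der}(b), the components of $G$ lie in $A^\dagger\otimes\C[e]$. Then
\eqref{eq:d2} gives
\[
(\partial^\dagger_\beta\otimes\id)(G)=[G,1\otimes x^+_\beta]=0 .
\]
By the same lemma, $G$ is a power series in $f\otimes e$ with constant term $1$.
In the abelian case this already gives $G=1$.

\subsection{A parity argument}\label{ssec:parity}
Let $j$ be Heisenberg, and recall the anti--involution $\rho$ from
\S\ref{ssec:shifted}. It anticommutes with $D$, and $\rho\sigma=(-1)^n\sigma\rho$
in degree $n$. Moreover,
\[
\rho(x^+_\beta)=-x^+_\beta,\qquad
\rho(x^-_\beta)=(-1)^{\beta(\lambda)+1}x^-_\beta,\qquad\rho(y^\pm)=y^\pm .
\]
Hence $\varrho=\rho\otimes\rho$ fixes $\sfr'$, $\sfr''$ and $G$, and changes the
sign of each of the four exponents in \eqref{eq:Theta}. As $\varrho$ reverses
products, $\varrho(\Theta)=\Theta^{-1}$. Thus
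\[
\Xi\,\varrho(\Xi)=G\Theta\cdot\Theta^{-1}G=G^2 .
\]
Applying $\varrho$ to \eqref{eq:Xi} gives
$\DD(\lambda;0)\cdot\varrho(\Xi)=\sfr'\varrho(\Xi)-\varrho(\Xi)\sfr''$. Combining
this with \eqref{eq:Xi}, we get
\[
\DD(\lambda;0)\cdot G^2=[G^2,\sfr''].
\]
A non--zero component of $G^2-1$ of least degree would be annihilated by
$\DD(\lambda;0)$, which Lemma~\ref{ssec:IE} excludes. So $G^2=1$, and $G=1$ since
its constant term is $1$. Therefore $\Xi=\Theta$, and \eqref{eq:Xi} is the
identity \eqref{eq:step}. This completes the proofs of
Proposition~\ref{ssec:step} and Theorem~\ref{ssec:main}.\qed

\section{Conclusions}\label{sec:concl}

We now derive the three consequences announced in the introduction, and say
what the theorem leaves open.

\subsection{The Khoroshkin--Tolstoy factorization}\label{ssec:KT}
In this subsection and the next, $\hbar$ is a formal variable of loop degree one,
and all $a_{k,r}$ are zero. The Yangian double $\mathrm D\Yhg$ is topologically
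generated by $x^\pm_{i,r},\xi_{i,r}$ with $r\in\Z$, subject to the relations of
\S\ref{ssec:Y}. We use the following results of Wendlandt.
\begin{itemize}\itemsep3pt
\item The shift $\tau_s$ extends to an injective homomorphism $\Phi_s$ on
$\mathrm D\Yhg$, with $\Phi_s(x^\pm_{i,r})=x_i^\pm[(z+s)^r]$ \cite{W1}.
\item $\mathrm D\Yhg$ is the restricted quantum double of $\Yhg$
\cite[Thm.~8.4]{W2}. The lower triangular factor $\boldR^-$ of its $R$--matrix is
the canonical tensor of the pairing between $Y^-_\hbar(\g)$ and its restricted
dual, and $(\id\otimes\Phi_{-s})(\boldR^-)=\RR^-(s)$ \cite[Thm.~9.6]{W2}.
\item $\RR^-(s)$ is homogeneous of loop degree zero when $s$ is given degree one,
and it specializes to the series of \S\ref{ssec:IE} \cite[App.~A]{W2}.
\end{itemize}
For $r\in\Z$, let $\sigma_k^r:Y^\pm\to\mathrm D\Yhg$ be the homomorphism
$x^\pm_{i,t}\mapsto x^\pm_{i,t+r\delta_{ik}}$. With $k=k(\beta)$, put
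\begin{align*}
&\omega^+_{\beta,n}=\sigma_k^{-n-1}(x^+_\beta)&&\text{if }m(\beta)=1,\\
&\omega^+_{\beta,2n}=\sigma_k^{-n-1}(y_k^+),\quad
\omega^+_{\beta,2n+1}=\sigma_k^{-n-1}(x^+_\beta)&&\text{if }m(\beta)=2.
\end{align*}
Then $\omega^+_{\beta,n}$ has loop degree $-n-1$, and
$\Phi_{-s}(\omega^+_{\beta,n})=\omega^+_{\beta,n}(s)$.

Following \cite[\S5]{KT}, a normal order also determines root vectors by
recursion. Put $e^-_{\alpha_i,n}=x^-_{i,n}$ and $e^+_{\alpha_i,n}=x^+_{i,-n}$. For
any other $\nu\in\Sigma$, choose a decomposition $\nu=\nu'+\nu''$ for which the
segment between $\nu'$ and $\nu''$ is minimal under inclusion, and put
$e^\pm_\nu=[e^\pm_{\nu'},e^\pm_{\nu''}]$.

\begin{cor}
For every semisimple $\g$, we have
\begin{equation}\label{eq:KT}
\boldR^-=\prod_{\nu\in\Sigma}^{\prec}
\exp\bigl(-\hbar\,\omega^-_\nu\otimes\omega^+_\nu\bigr).
\end{equation}
Equivalently, the ordered monomials
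\[
\prod^\prec_{\nu}(\hbar\,\omega^-_\nu)^{n_\nu}\qquad\text{and}\qquad
\prod^\prec_{\nu}\frac{(-\omega^+_\nu)^{n_\nu}}{n_\nu!}
\]
are dual to each other. Moreover, $\omega^-_{\beta,n}\in\C^\times e^-_{\beta,n}$ and
$\omega^+_{\beta,n}\in\C^\times e^+_{\beta,n+1}$.
\end{cor}

\begin{proof}
Both sides of \eqref{eq:main} are homogeneous and agree at $\hbar=1$, so they agree
for formal $\hbar$. Thus the two sides of \eqref{eq:KT} have the same image under
$\id\otimes\Phi_{-s}$. The ordered monomials in the $\omega^-_\nu$ form a
homogeneous PBW basis of $Y^-_\hbar(\g)$. Expand the first tensor factor in this
basis and use the injectivity of $\Phi_{-s}$. This gives \eqref{eq:KT} and the
duality.

For the last claim we argue by induction on the height of $\beta$. Let
$k=k(\beta)$. If $m(\beta)=1$, every decomposition of $(\beta,n)$ has the form
$(\beta-\gamma,n-r)+(\gamma,r)$ with $k(\gamma)>k$. Replacing $r>0$ by $0$ shrinks
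the segment, so a minimal one has $r=0$. Since $\sigma_k$ fixes $x^\pm_\gamma$, we
get $e^\pm_{\beta,n}\in\C^\times\sigma_k^{\mp n}(x^\pm_\beta)$.

If $m(\beta)=2$, the decompositions are $(\gamma,r)+(\beta-\gamma,r')$ with
$\gamma\in\Phi_1$ and $r\geq r'$, and minimality forces $r-r'\leq1$. For $r=r'$ we
get $e^\pm_{\beta,2r}\in\C^\times\sigma_k^{\mp r}(x^\pm_\beta)$. For $r=r'+1$, the
segment with $\gamma=\alpha_k$ lies in all the others, because $\gamma(h_k)<2$ for
$\gamma\neq\alpha_k$. By \eqref{eq:ypm}, the resulting commutators are non--zero
multiples of $\sigma_k^{r'}(y_k^-)$ and $\sigma_k^{-r'-1}(y_k^+)$.
\end{proof}

\subsection{Examples}\label{ssec:ex}
Let $\g=\mathfrak{sl}_3$, with $d_1=d_2=1$. With $n$ increasing from right to left,
formula \eqref{eq:KT} reads
\begin{align*}
\boldR^-={}&\prod_{n\geq0}^{\leftarrow}
\exp\bigl(-\hbar\,x^-_{2,n}\otimes x^+_{2,-n-1}\bigr)\\
&\cdot\prod_{n\geq0}^{\leftarrow}
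\exp\bigl(-\hbar\,[x^-_{2,0},x^-_{1,n}]\otimes[x^+_{1,-n-1},x^+_{2,0}]\bigr)
\exp\bigl(-\hbar\,x^-_{1,n}\otimes x^+_{1,-n-1}\bigr).
\end{align*}
The factors for $\alpha_1$ and $\alpha_1+\alpha_2$ alternate. This is why there is
no conflict with \cite{AGW}, where each positive root occupies a single block.

For $\g$ of type $\mathsf G_2$, let $\alpha_1$ be the long simple root, so that
$\theta=2\alpha_1+3\alpha_2$. Put
$\Omega_i=x^-_{\alpha_1+i\alpha_2}\otimes x^+_{\alpha_1+i\alpha_2}$. The first line
above is unchanged, and the second becomes
\[
\prod_{n\geq0}^{\leftarrow}(\sigma_1^n\otimes\sigma_1^{-n-1})
\Bigl(e^{-\hbar\,y^-\otimes x^+_\theta}\,e^{-\hbar(\Omega_3+\Omega_2)}\,
e^{-\hbar\,x^-_\theta\otimes y^+}\,e^{-\hbar(\Omega_1+\Omega_0)}\Bigr).
\]

\subsection{Finite-dimensional representations}\label{ssec:fd}
We return to $\hbar\in\C^\times$. Let $\varphi:Y\to\operatorname{End}(W)$ be a
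finite-dimensional representation. The polynomials $g$ with
$\varphi(x^-_k[g])=0$ form a non--zero subspace of $\C[z]$, and commuting with
$\Top(h_k)$ shows that it is an ideal. Let $P_k$ be its monic generator.

\begin{cor}
For each $k$, let the sequence $(a_{k,r})_{r\geq0}$ begin with the roots of $P_k$,
counted with multiplicity. Then
\[
(\varphi\otimes\id)(\RR^-(s))=
\prod_{\substack{(\beta,n)\in\Sigma\\ n<m(\beta)\deg P_{k(\beta)}}}^{\prec}
\exp\bigl(-\hbar\,\varphi(\omega^-_{\beta,n})\otimes\omega^+_{\beta,n}(s)\bigr).
\]
This is a finite product of exponentials of nilpotent elements.
\end{cor}
\begin{proof}
If $n\geq\deg P_k$, then $P_k$ divides $\pi_{k,n}$. So $\varphi\circ\sigma^-_{k,n}$
annihilates every element of $Y^-$ whose weight involves $\alpha_k$, and the
omitted factors equal $1$. Each $\varphi(\omega^-_{\beta,n})$ has non--zero weight,
hence is nilpotent.
\end{proof}

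On a second finite-dimensional module, $x_k^+[g]$ depends only on $g$ modulo a
fixed polynomial. So each factor is separately a rational function of $s$. This
refines the rationality of $\RR^-(s)$ proved in \cite{GTLW}; see also \cite{Z2}.

\subsection{Theta series}\label{ssec:theta}
Let $\g$ be simple and $\hbar=1$. For a node $j$ with fundamental coweight
$\lambda$, Zhang \cite[\S\S4--5]{Z1} constructs a series
$S_j(u)\in1+u^{-1}Y^0\pow{u^{-1}}$. Conjugation by $S_j(u)^{\mp1}$ acts on $Y^\pm$
as $\sigma_{j,1-z/u}$. The Theta series
$\Theta_j(u)=\sum_{\gamma\in\sfQ_+}\Theta_{j,\gamma}(u)$ is defined by
\[
\Delta(S_j(u))=(1\otimes S_j(u))
\Bigl(\sum_{\gamma\in\sfQ_+}(-u)^{-\gamma(\lambda)}\Theta_{j,\gamma}(u)\Bigr)
(S_j(u)\otimes1).
\]
Here $\Theta_{j,\gamma}(u)$ has coefficients in $Y_{-\gamma}\otimes Y_\gamma$,
$\Theta_{j,0}(u)=1\otimes 1$, and $\Delta$ is the standard coproduct, for which
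$\Delta(\Top(h))=\Top(h)\otimes1+1\otimes\Top(h)+\sfr(h)$.

\begin{cor}
If $j$ is abelian, then $\Theta_j(u)=e^{\Omega_{\Phi_1}}$. If $j$ is Heisenberg, then
\[
\Theta_j(u)=e^{\Omega_\sfP}\;e^{x^-_\theta\otimes(y^+-ux^+_\theta)}\;
e^{\Omega_{\sfP'}}\;e^{(y^--ux^-_\theta)\otimes x^+_\theta}.
\]
\end{cor}
\begin{proof}
The assertion is that $\Theta_j(u)=(\tau_{-u}\otimes\tau_{-u})(\Theta^{-1})$. Since
$\Delta(S_j(u))$ commutes with $\Delta(\Top(h))$, the element $X=\Theta_j(u)$
satisfies
\[
\DD(h;0)\cdot X=X\,(\sigma_{j,z-u}\otimes\id)(\sfr(h))
-(\id\otimes\sigma_{j,z-u})(\sfr(h))\,X
\]
for all $h\in\h$. On the components with $\gamma(\lambda)=0$, the right--hand side
is a commutator with $X$. By Lemma~\ref{ssec:IE} and induction on the height, these
components of $X$ vanish for $\gamma\neq0$. By the same lemma, the other components
are then determined by the equation for $h=\lambda$. By \eqref{eq:step} and
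\eqref{eq:tauD}, that equation is also solved by
$(\tau_{-u}\otimes\tau_{-u})(\Theta^{-1})$.
\end{proof}

In type $\mathsf A$ every node is abelian, and we recover Milot's formula \cite{M}.

\subsection{Comparison with quantum affine algebras}\label{ssec:qla}
For $U_q(\widehat\g)$, the product formula of Damiani \cite{Da} was extended by Ito
\cite{I} to all convex orders on the positive affine roots. Both rely on the action
of the affine braid group. The proof above uses only translations, and this is what
singles out the orders of \S\ref{ssec:order}.

When $\ell>1$ these orders have infinite intervals. So Theorem~\ref{ssec:main} does
not decide the narrower question, raised in \cite[\S4.2]{AGW}, of whether a product
formula exists for an order with finite intervals. It does show that $\RR^\pm(s)$
have explicit product formulae in every type. Together with the formula for
$\RR^0(s)$ in \cite[Thm.~6.7]{GTLW}, this makes all three factors of Drinfeld's
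universal $R$--matrix explicit.

\end{document}
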